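# Derived equivalence: from Calabi–Yau fibrations to holomorphic forms

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study derived equivalences of smooth complex projective varieties, with no assumption on the canonical class. We attach to every such variety an almost holomorphic fibration with Calabi–Yau fibres, and we prove that every derived equivalence is generically a family of equivalences between these fibres. In particular, a variety with no non-trivial Calabi–Yau fibration is K-equivalent to all of its Fourier–Mukai partners. We then pass, as Ganatra, Perutz and Sheridan do in mirror symmetry, from an equivalence of categories over a base to an isomorphism of variations of Hodge structure. This shows that all the numbers $h^{p,0}$ are derived invariants unless the fibres have Albanese fibres of dimension at least six. This covers, in every dimension $n$, the varieties whose Kodaira, anti-Kodaira or Albanese dimension is at least $n-5$. The excluded case remains open.

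**Contents.** 1. Introduction. 2. Fibrations from kernels. 3. Variations of Hodge structure with collapsed grading. 4. Proofs.

## 1 Introduction

### 1.1 Standing notation

Let $X$ and $Y$ be smooth connected complex projective varieties, with $\dim X=n$. Let $\Phi:D^b(X)\to D^b(Y)$ be a $\mathbb C$-linear exact equivalence. By Orlov's theorem it has a kernel $E\in D^b(X\times Y)$, and $\dim Y=n$. We write $Z\subset X\times Y$ for the support of $E$.

A *fibration* on $X$ is a smooth projective morphism $f:U\to B$ with connected fibres, where $U\subset X$ is open and dense and $B$ is a smooth affine variety. Its fibres are closed in $X$. We identify two fibrations if they agree after shrinking their bases.

A smooth connected projective variety $F$ is *Calabi–Yau* if $c_1(F)=0$ in $H^2(F;\mathbb R)$. Points, abelian varieties and Enriques surfaces all qualify.

We denote by $T^p(X)\subset H^p(X;\mathbb Q)$ the smallest rational sub-Hodge structure whose complexification contains $H^{p,0}(X)$. Similarly, $\mathbb T^k(f)\subset R^kf_*\mathbb Q$ is the smallest subvariation containing the $(k,0)$-part.

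### 1.2 Fourier–Mukai partners and the canonical class

If $K_X$ or $-K_X$ is ample, then $Y\cong X$ [BO]. If one of them is big, then $X$ and $Y$ are *K-equivalent*: they are birational, and their canonical divisors agree on a common resolution [Ka]. Among surfaces, non-isomorphic partners occur only for K3, abelian and elliptic surfaces [BM, Ka, Ue].

These results suggest that every derived equivalence is generically a family of equivalences between Calabi–Yau varieties. Toda [To] and Lieblich–Olsson [LO] proved statements of this kind for the maps defined by pluricanonical systems. Those maps need not have Calabi–Yau fibres, and they give no information when no multiple of $K_X$ moves. Our first theorem settles the question for all varieties.

**Theorem A.** *One can attach to every $X$ a fibration $f_X$ with Calabi–Yau fibres, such that the following holds for every equivalence $\Phi$. After shrinking, the bases of $f_X:U\to B$ and $f_Y:U'\to B'$ can be identified so that:*

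1. *$Z\cap(U\times Y)=Z\cap(X\times U')\subset U\times_BU'$;*
2. *$E|_{U\times U'}$ is the push-forward of a perfect complex $P$ on $U\times_BU'$;*
3. *for each $b\in B$, the restriction $P_b$ is the kernel of an equivalence between the derived categories of the fibres over $b$.*

### 1.3 Hodge numbers

A conjecture attributed to Kontsevich, and motivated by [Ko], says that $X$ and $Y$ have the same Hodge numbers. Orlov's conjecture on motives [Or] predicts isomorphisms of rational Hodge structures. Even the case of the numbers $h^{p,0}$ is open. Lombardi and Popa showed that this case is equivalent to the derived invariance of the cohomology support loci of the canonical bundle [LP].

The invariance of $h^{1,0}$ is due to Popa and Schnell [PS]. Abuaf's recent papers [Ab1, Ab2] treat $h^{n-2,0}$ and $h^{2,0}$, and describe what is known in low dimension. For the middle range $3\le p\le n-3$, results are available for special classes of varieties. These include varieties with $\pm K_X$ big [Ka], varieties of maximal Albanese dimension [CP], and symplectic varieties of various kinds [Ta, Ab2].

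**Theorem B.** *Let $F$ be a fibre of $f_X$.*

1. *If $F$ is a point, then $X$ and $Y$ are K-equivalent, and have the same Hodge numbers.*
2. *If $\dim F-h^{1,0}(F)\le5$, then $T^p(X)\cong T^p(Y)$ as rational Hodge structures for every $p$. In particular, $h^{p,0}(X)=h^{p,0}(Y)$ for every $p$, and $\chi(\mathcal O_X)=\chi(\mathcal O_Y)$.*

**Remark 1.1.** Theorem B falls short of the full conjecture, even for $h^{p,0}$. The first case of that statement which it does not reach is $h^{3,0}$ of a Calabi–Yau sixfold with $h^{1,0}=0$. The number $h^{3,0}$ of a Calabi–Yau sixfold is also left open in [Ab1].

### 1.4 Variations of Hodge structure from categories

Our method shares its outline with that of Ganatra, Perutz and Sheridan [GPS], whose argument has two steps. First, an equivalence of categories *over a base* gives an isomorphism of variations of Hodge structure. The cohomological grading of these variations is collapsed modulo $2$, and the Mukai pairing replaces the polarization. Second, the lost grading is restored from intrinsic data, after which numerical invariants can be read off.

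An equivalence $\Phi$ comes with no base, and Theorem A supplies one. In [GPS] the grading is restored using maximally unipotent monodromy, which we do not have. We use instead the Hodge–Riemann relations and the action of Hochschild cohomology. For Calabi–Yau fibres these restore enough of the grading.

**Theorem C.** *Let $f:U\to B$ and $g:U'\to B$ be smooth projective families of $d$-dimensional Calabi–Yau varieties over a smooth connected base. Suppose that a perfect complex $P$ on $U\times_BU'$ restricts to the kernel of an equivalence over every point of $B$. Then*
$$\mathbb T^k(f)\cong\mathbb T^k(g)$$
*as rational variations of Hodge structure, for $k\le2$ and for $k\ge d-2$. If a fibre $F$ of $f$ satisfies $d-h^{1,0}(F)\le5$, this holds for every $k$.*

### 1.5 From the fibres to the total space

Let $H$ be a graded-polarizable rational mixed Hodge structure. We write $\tau^pH$ for the sum of those simple sub-Hodge structures of $\mathrm{Gr}^W_pH$ which have a non-zero $(p,0)$-part.

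**Proposition 1.2.** *For any fibration $f:U\to B$ on $X$,*
$$T^p(X)\cong\bigoplus_k\tau^pH^{p-k}\big(B,\mathbb T^k(f)\big).$$

Theorems A and C and Proposition 1.2 are proved in §4.

### 1.6 Proof of Theorem B

Suppose that $F$ is a point. By Theorem A, $Z$ contains the closure of the graph of a birational map. Let $\widetilde Z$ be a resolution of this closure, with maps $\pi$ and $\pi'$ to $X$ and $Y$. Write
$$K_{\widetilde Z}=\pi^*K_X+D=\pi'^*K_Y+D',$$
where $D$ and $D'$ are effective and are exceptional for $\pi$ and $\pi'$ respectively. By Lemma 2.3(2) below, $D-D'$ is numerically trivial. The negativity lemma for $\pi$ gives $D'\ge D$, and for $\pi'$ it gives $D\ge D'$. So $X$ and $Y$ are K-equivalent, and their Hodge numbers agree by motivic integration [DL].

For part (2), Theorem A allows us to apply Theorem C to $f_X$ and $f_Y$. Hence the right-hand sides of Proposition 1.2 for $X$ and for $Y$ are isomorphic. ∎

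**Remark 1.3.** Since $B$ is affine of dimension $n-d$, where $d=\dim F$, only the terms with $p-n+d\le k\le p$ contribute in Proposition 1.2. Thus $T^p(X)\cong T^p(Y)$ without any hypothesis when $p\le2$ or $p\ge n-2$. We claim no novelty for the resulting equalities of Hodge numbers.

### 1.7 Application: varieties of large Kodaira or Albanese dimension

**Corollary 1.4.** *We have $T^p(X)\cong T^p(Y)$ for every $p$ in each of the following cases:*

1. *$\kappa(X,K_X)\ge n-5$ or $\kappa(X,-K_X)\ge n-5$;*
2. *the Albanese image of $X$ has dimension at least $n-5$;*
3. *$n=6$, unless $X$ is Calabi–Yau with $h^{1,0}(X)=0$.*

*Proof.* Let $F$ be a general fibre of $f_X$. A non-zero section of a numerically trivial line bundle on $F$ vanishes nowhere. Hence the ratio of two non-zero sections of $\mathcal O(lK_X)$, for $l\in\mathbb Z$, is constant on $F$. It follows that $\dim F\le n-\kappa(X,\pm K_X)$, which gives (1).

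In case (2), the Albanese map of $X$ has general fibres of dimension at most $5$, and so does its restriction to $F$. Thus $h^{1,0}(F)\ge\dim F-5$.

In case (3), either $F\ne X$ or (2) applies. ∎

**Example 1.5.** Suppose that $X$ maps onto a variety $S$ of general type, and that $-K_X$ is big on the general fibre. Subvarieties through a very general point of $S$ are of general type, and a Calabi–Yau variety cannot dominate a positive-dimensional variety of general type. So a very general $F$ lies in a fibre of $X\to S$, and bigness forces it to be a point. By Theorem B(1), every partner of $X$ is K-equivalent to $X$. If $0<\dim S<n$, neither $K_X$ nor $-K_X$ need have an effective multiple.

## 2 Fibrations from kernels

### 2.1 Quotients by relations

For a relation $R$ and a subset $S$, we write $R(S)$ for the set of points related to some point of $S$. We write $R^N$ for the $N$-fold composite.

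**Definition 2.1.** A closed subset $R\subset X\times X$ is *admissible* if it is symmetric, contains the diagonal, and $R(x)$ is connected for every $x$.

A finite union of admissible relations is admissible. The next lemma is a form of Campana's quotient theorem [Ca]. We include the proof, because the sets $R(x)$ may be reducible and may jump in dimension.

**Lemma 2.2.** *If $R$ is admissible, there are a fibration on $X$ and an integer $N$ such that every fibre $F$ satisfies $R(F)=F$ and $F\times F\subset R^N$. In particular, the fibres are classes of the equivalence relation generated by $R$.*

*Proof.* Each $R^N$ is closed, so the function $x\mapsto\dim_xR^N(x)$ is upper semicontinuous. Let $d_N$ be its generic value, and put $d=\max_Nd_N$. Call $x$ *very general* if the generic value is attained at $x$ for every $N$.

Call an irreducible closed subset $S$ *linked* if $S\times S\subset R^N$ for some $N$. A linked subset through a very general point has dimension at most $d$. Every very general point lies on a linked subset of dimension $d$.

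The condition $S\times S\subset R^N$ on the support $S$ of a cycle is closed in the Chow variety. Since $\mathbb C$ is uncountable, we can choose $N$ and an irreducible projective subvariety $M\subset\mathrm{Chow}_d(X)$ with these properties:

- the reduced irreducible cycles form a dense open subset $M^0\subset M$;
- the supports $F_t$, for $t\in M$, cover $X$ and satisfy $F_t\times F_t\subset R^N$.

All the $F_t$ are connected. The incidence variety $\mathcal F=\{(t,x):x\in F_t\}$ is irreducible, and $\mathrm{ev}:\mathcal F\to X$ is onto. Call $t\in M^0$ *good* if $F_t$ contains a very general point. Good points are dense in $M$.

*Claim.* Let $t$ be good, and let $M'\subset M$ be an irreducible closed subset meeting $M^0$. Suppose that $F_s$ meets $R(F_t)$ for all $s\in M'$, and that these $F_s$ cover $F_t$. Then $M'=\{t\}$.

Indeed, $S=\bigcup_{s\in M'}F_s$ is closed and irreducible, and $S\times S\subset R^{3N+2}$. It contains $F_t$, so it equals $F_t$ for reasons of dimension. Hence every point of $M'\cap M^0$ equals $t$, which proves the claim.

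We apply the claim three times. First, choose $(t,x)\in\mathcal F$ with $t\in M^0$ and $x$ very general. The claim shows that $t$ is an isolated point of $\mathrm{ev}^{-1}(x)$. So $\mathrm{ev}$ is generically finite.

Second, choose a dense open subset $X^0\subset X$ over which $\mathrm{ev}$ is finite and étale, and which meets no $F_s$ with $s\notin M^0$. Choose a good $t$ such that $F_t$ meets $X^0$. If $\deg\mathrm{ev}>1$, then $\mathrm{ev}^{-1}(F_t\cap X^0)$ has an irreducible component which is disjoint from $\{t\}\times F_t$ and dominates $F_t$. The closure of its image in $M$ contradicts the claim. So $\mathrm{ev}$ is birational, and its fibres are connected because $X$ is normal.

Third, for $t\in M$ consider
$$M_t=\{s\in M:F_s\cap R(F_t)\ne\emptyset\}.$$
This set contains $t$. It is connected, being the image of $\mathrm{ev}^{-1}(R(F_t))$. For good $t$, the claim therefore gives $M_t=\{t\}$. The sets $M_t$ are the fibres of a closed subset of $M\times M$, so $M_t=\{t\}$ for all $t$ in a dense open subset $B\subset M$.

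For $t\in B$, the set $R(F_t)$ meets no $F_s$ with $s\neq t$, and so it equals $F_t$. Moreover, $\mathrm{ev}$ maps $\mathcal F|_B$ bijectively onto the open set $U=X\setminus\mathrm{ev}(\mathcal F|_{M\setminus B})$. This map is an isomorphism by Zariski's main theorem. We obtain a projective morphism $U\to B$, which becomes a fibration after shrinking $B$. ∎

### 2.2 The support of a kernel

We recall two standard facts; see [Ka] and [H, §6.1].

**Lemma 2.3.**

1. *The projections from $Z$ to $X$ and to $Y$ are surjective, with connected fibres.*
2. *For every morphism from a smooth complete curve to $Z$, the pull-backs of $K_X$ and $K_Y$ have the same degree.*

Regard $Z$ as a relation from $X$ to $Y$. Its transpose $Z^t$ is the support of the kernel of $\Phi^{-1}$. By Lemma 2.3(1), the relation $R_\Phi=Z^t\circ Z$ on $X$ is admissible.

Let $\Sigma$ be a finite non-empty set of equivalences from $D^b(X)$ to derived categories of smooth projective varieties. Put $R_\Sigma=\bigcup_{\Phi\in\Sigma}R_\Phi$, and let $f_\Sigma$ be the fibration given by Lemma 2.2.

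**Lemma 2.4.** *The fibres of $f_\Sigma$ are Calabi–Yau.*

*Proof.* Let $F$ be a fibre, and fix $x_0\in F$. Consider chains $(x_0,y_1,x_1,\dots,y_N,x_N)$ in which, for each $i$, both $(x_{i-1},y_i)$ and $(x_i,y_i)$ lie in the support of the kernel of some $\Phi_i\in\Sigma$. These chains form a projective scheme, which $x_N$ maps onto $F$.

Given an irreducible curve $C\subset F$, choose a smooth complete curve mapping to this scheme and onto $C$. Lemma 2.3(2), applied $2N$ times, gives
$$\deg x_N^*K_X=\deg x_0^*K_X=0.$$
So $K_F=K_X|_F$ is numerically trivial. ∎

### 2.3 Descent of the kernel

The next lemma is close to results of [To] and [LO].

**Lemma 2.5.** *Let $f:U\to B$ and $g:U'\to B$ be fibrations on $X$ and $Y$. If they satisfy statement (1) of Theorem A, then they satisfy (2) and (3).*

*Proof.* Put $A=\mathcal O(B)=\mathcal O(U)$ and $E_U=E|_{U\times U'}$. Convolution with $E$ is an $A$-linear equivalence $D^b(U\times X)\to D^b(U\times Y)$. It takes the structure sheaf of the diagonal to $E|_{U\times Y}$, which is supported in $U\times U'$. Therefore
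$$\mathrm{Ext}^{<0}(E_U,E_U)=0,\qquad\mathrm{End}(E_U)=A.$$

The dg algebra $\mathrm{REnd}(E_U)$ is linear over $A\otimes A$. Each function $a\otimes1-1\otimes a$ vanishes on the support of $E_U$, so it acts nilpotently. It thus maps to zero in the reduced ring $\mathrm{End}(E_U)$. Consequently $\tau_{\le0}\mathrm{REnd}(E_U)$ is quasi-isomorphic, as a dg algebra over $A\otimes A$, to the diagonal quotient $A$.

This makes $E_U$ a module over
$$\mathcal O_{U\times U'}\otimes^L_{A\otimes A}A=\mathcal O_{U\times_BU'},$$
where the equality holds by flatness. Equivalently, $E_U$ is the push-forward of a complex $P$ on $U\times_BU'$. This complex is bounded and coherent, hence perfect.

The inverse kernel descends in the same way, to a complex $P'$. By the support condition and base change, the convolution of $P$ and $P'$ over $B$ pushes forward to $\mathcal O_\Delta$ on $U\times U$. Push-forward along a closed immersion is exact and fully faithful on sheaves. So the relative convolution is itself the structure sheaf of the diagonal of $U\times_BU$. The same holds in the other order. Since $f$ and $g$ are flat, restriction to a fibre commutes with convolution, and $P_b$ and $P'_b$ are inverse kernels. ∎

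## 3 Variations of Hodge structure with collapsed grading

In this section we work in the setting of Theorem C. Fix $b\in B$, and let $F$ and $F'$ be the fibres of $f$ and $g$ over $b$. Write
$$H^k=H^k(F;\mathbb Q),\qquad V=\bigoplus_kH^k,\qquad T^k=\mathbb T^k(f)_b.$$
Primes denote the corresponding objects for $F'$.

### 3.1 What the categories determine

The space $\bigoplus_{r+s=a}H^s(F,\wedge^r\mathcal T_F)$ acts on $V_{\mathbb C}$ by contraction. Let $I_a\subset\mathrm{End}(V_{\mathbb C})$ be its image.

**Proposition 3.1.** *The Mukai vector of $P_b$ induces an isomorphism $\varphi:V\to V'$ with the following properties.*

1. *It preserves the grading by $p-q$, and hence parity.*
2. *It preserves the Mukai pairing $\langle x,y\rangle=\sum_k i^k\int_Fx_k\cup y$, where $x_k$ is the component of $x$ of degree $k$.*
3. *It conjugates $I_a$ to $I'_a$.*

Parts (1) and (2) are [H, Propositions 5.39 and 5.44], specialized to $c_1=0$. Part (3) combines the Morita invariance of the action of Hochschild cohomology on Hochschild homology with the comparison theorems of [CRV, MS]. This combination is also the one used in [Ta].

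The Mukai vectors of the $P_b$ are restrictions of one rational class on $U\times_BU'$. Thus $\varphi$ extends to an isomorphism of local systems which satisfies (1) over every point of $B$.

For $|z|=1$, let $\theta(z)$ act on $H^{p,q}(F)$ by $z^{p-q}$. Parallel transport from other fibres gives further circle actions on $V_{\mathbb R}$. Let $G\subset GL(V)$ be the smallest $\mathbb Q$-algebraic subgroup containing the monodromy and all of these circles. We use $\varphi$ to identify $V$ with $V'$. Then $G=G'$, although the two gradings by degree may differ.

The group $G$ acts on $V$ by graded ring automorphisms. The $G$-stable subspaces of $H^k$ are exactly the fibres of rational subvariations of $R^kf_*\mathbb Q$. These variations are polarizable, so $V$ is a faithful semisimple representation and $G$ is reductive.

Define the *level* of an irreducible representation of $G$ over $\mathbb Q$ to be the largest weight of $\theta$ on its complexification. Then $T^k$ is the sum of the summands of $H^k$ of level $k$. A $G$-isomorphism $T^k\cong T'^k$ commutes with the monodromy and with all the circles, and both sides have weight $k$. It therefore gives an isomorphism $\mathbb T^k(f)\cong\mathbb T^k(g)$.

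We will use the fact that two representations of $G$ which become isomorphic over $\mathbb C$ are isomorphic over $\mathbb Q$.

### 3.2 The grading modulo four

Let $\omega\in H^2$ be the restriction of a relatively ample class, and let $L$ be cup product with $\omega$. Hard Lefschetz gives a rational $\mathfrak{sl}_2$-triple $(L,\deg-d,\Lambda)$ which commutes with $G$. Put
$$w=\exp(L)\exp(-\Lambda)\exp(L).$$
Define $w'$ in the same way, using $F'$.

For a single variety, the numerical content of the next lemma is the invariance of signatures studied in [Ab1]. We need an isomorphism of representations. The usual argument for the conjugacy of Cartan involutions provides one.

**Lemma 3.2.** *The operator $s=w^{-1}w'$ is diagonalizable with positive real eigenvalues, and $w'=s^{-1/2}ws^{1/2}$. Consequently, for each $r\in\mathbb Z/4$ there is a $G$-isomorphism*
$$\bigoplus_{k\equiv r}H^k\cong\bigoplus_{k\equiv r}H'^k.$$

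*Proof.* Put $\epsilon=1$ on even classes and $\epsilon=-i$ on odd classes, and define
$$Q(x,y)=\epsilon\,\langle\theta(i)x,\bar y\rangle.$$
By Proposition 3.1, $F$ and $F'$ give the same form $Q$.

Let $\alpha$ be primitive of type $(p,q)$, and put $k=p+q$ and $\ell=d-k$. Then
$$w\left(\frac{L^j\alpha}{j!}\right)=(-1)^j\frac{L^{\ell-j}\alpha}{(\ell-j)!}.$$
Since $\epsilon i^k=(-1)^{k(k-1)/2}$, the number $Q(L^j\alpha,wL^j\alpha)$ is a positive multiple of
$$(-1)^{k(k-1)/2}\,i^{p-q}\int_F\alpha\cup\bar\alpha\cup\omega^\ell.$$
Distinct Lefschetz and Hodge components are orthogonal for the form $Q(x,wy)$. By the Hodge–Riemann relations, this form is Hermitian and positive definite. The same holds for $Q(x,w'y)=Q(x,wsy)$. Hence $s$ is positive and self-adjoint for the first form.

Both $w^2$ and $w'^2$ equal $(-1)^{\deg-d}$, an operator which depends only on parity. It follows that $wsw^{-1}=s^{-1}$. Therefore
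$$s^{-1/2}ws^{1/2}=ws=w'.$$

The operator $s^{1/2}$ commutes with $G$, so corresponding eigenspaces of $w$ and $w'$ are isomorphic representations. Finally, $w$ is conjugate to $i^{\deg-d}$ by an element of $SL_2(\mathbb C)$, which commutes with $G$, and likewise for $w'$. ∎

### 3.3 Degrees one and two

Taelman [Ta] used Hochschild cohomology to recover the grading for holomorphic symplectic varieties. We apply a related idea inside $\mathrm{End}(V)$, on which $\mathfrak{sl}_2$ acts by commutators.

**Lemma 3.3.** *For $a=1,2$, the subspace $I_a$ is stable under $\mathfrak{sl}_2$.*

*Proof.* Contraction with $\xi\in H^s(F,\wedge^r\mathcal T_F)$ has degree $s-r$. Up to sign, its commutator with $L$ is contraction with
$$\omega\lrcorner\,\xi\in H^{s+1}(F,\wedge^{r-1}\mathcal T_F).$$
So $I_a$ is stable under $\mathrm{ad}\,L$, and it is graded, with degrees $-a,-a+2,\dots,a$.

Choose a Ricci-flat Kähler form representing $\omega$. By Bochner's principle [Be], the holomorphic tensor fields on $F$ are exactly the parallel ones. The Kähler form identifies parallel $a$-vector fields with parallel $(0,a)$-forms. Hence $(\mathrm{ad}\,L)^a$ maps the degree $-a$ part of $I_a$ onto the degree $a$ part. It is injective there, because $\mathrm{End}(V_{\mathbb C})$ is an $\mathfrak{sl}_2$-module.

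For $a\le2$, this says that $I_a$ satisfies hard Lefschetz. So $I_a$ is spanned by iterated images under $\mathrm{ad}\,L$ of its primitive elements. These elements are also primitive in $\mathrm{End}(V_{\mathbb C})$, which proves the lemma. ∎

**Lemma 3.4.** *We have $H^1\cong H'^1$ and $T^2\cong T'^2$ as representations of $G$.*

*Proof.* For $a=1,2$, let $W_a\subset\mathrm{End}(V)$ be the smallest $G$-stable rational subspace whose complexification contains $I_a$. By Proposition 3.1(3), $W_a=W'_a$. Both $\mathfrak{sl}_2$-actions are rational and commute with $G$. By Lemma 3.3 and minimality, both preserve $W_a$.

For the grading coming from $F$, the degrees in $W_a$ lie among $-a,-a+2,\dots,a$. The degree $a$ part is the smallest $G$-stable rational subspace whose complexification contains the operators of cup product with $H^{0,a}(F)$. Cup product embeds $H^a$ equivariantly in $\mathrm{End}(V)$, so this part is isomorphic to $T^a$. By hard Lefschetz, so is the degree $-a$ part. The same statements hold for $F'$.

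For $a=1$ we obtain $H^1\oplus H^1\cong W_1\cong H'^1\oplus H'^1$.

For $a=2$, the $(-1)$-eigenspace of $\mathrm{Ad}(w)$ on $W_{2,\mathbb C}$ is isomorphic to the sum of the parts of degree $\pm2$. It is thus isomorphic to $T^2_{\mathbb C}\oplus T^2_{\mathbb C}$. The operator $\mathrm{Ad}(s)$ preserves $W_2$ and is diagonalizable with positive eigenvalues. So $\mathrm{Ad}(s^{1/2})$ is a polynomial in it, and preserves $W_{2,\mathbb C}$. By Lemma 3.2, it identifies the $(-1)$-eigenspaces of $\mathrm{Ad}(w')$ and $\mathrm{Ad}(w)$.

Both assertions now follow by semisimplicity. ∎

### 3.4 Removing the Albanese variety

Put $q=h^{1,0}(F)$ and $m=d-q$. By Lemma 3.4 these numbers are the same for $F'$.

By Bochner's principle, $A=\mathrm{Aut}^0(F)$ is an abelian variety which maps to $\mathrm{Alb}(F)$ by an isogeny. Let $\Gamma$ be the kernel of this isogeny, and let $F_0$ be an Albanese fibre. Then $F_0$ is smooth and connected of dimension $m$, and $F=(A\times F_0)/\Gamma$. Hence $V$ is free over $\wedge^\bullet H^1$, and
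$$V_0:=V/(H^1\cdot V)\cong H^\bullet(F_0;\mathbb Q)^\Gamma.$$
The quotient $V_0$ is a graded representation of $G$. Since $G$ is reductive, there is an isomorphism of graded representations
$$V\cong\wedge^\bullet H^1\otimes V_0.\tag{3.1}$$
The summands of $V_0^j$ have level at most $\min(j,2m-j)$. Hard Lefschetz on $F_0$ gives $G$-isomorphisms $L^j:V_0^{m-j}\to V_0^{m+j}$.

**Lemma 3.5.** *The representations $V_0$ and $V_0'$ are isomorphic as $\mathbb Z/4$-graded representations of $G$.*

*Proof.* Let $\zeta^4=1$ and $u\in G(\mathbb C)$. By (3.1) and Lemmas 3.2 and 3.4,
$$\det(1+\zeta u\mid H^1)\cdot\Big(\mathrm{tr}(u\zeta^{\deg}\mid V_0)-\mathrm{tr}(u\zeta^{\deg}\mid V_0')\Big)=0.$$
It suffices to show that the determinant does not vanish identically on any component of $G_{\mathbb C}$. The graded characters then agree everywhere.

The identity component contains all the circles, so every component contains a monodromy element $\gamma$. It then contains $\gamma\theta(z)$ for all $z\in\mathbb C^*$. The coefficient of $z^q$ in $\det(1+\zeta\gamma\theta(z)\mid H^1)$ is
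$$\zeta^q\det\big(\mathrm{pr}^{1,0}\circ\gamma\mid H^{1,0}\big).$$
The Hermitian form of the polarization is positive on $\gamma H^{1,0}$ and negative on $H^{0,1}$. These subspaces therefore meet in zero, and the coefficient is non-zero. ∎

## 4 Proofs

**Proof of Theorem A.** Among the finite sets $\Sigma$ of §2.2, choose one for which the fibres of $f_\Sigma$ have the largest dimension. Call this dimension $d(X)$, and put $f_X=f_\Sigma$. Its fibres are Calabi–Yau by Lemma 2.4.

If $\Sigma$ is enlarged, a general fibre is contained in a fibre of the new fibration. Both are irreducible, so they are equal by maximality. Thus enlarging $\Sigma$ does not change $f_X$. In particular, $f_X$ does not depend on the choice of $\Sigma$.

Given $\Phi$, we may assume that $\Phi\in\Sigma$. The relation $R'=Z\circ R_\Sigma\circ Z^t$ on $Y$ is admissible. Let $g:U'\to B'$ be its fibration. If $C$ is a class of the equivalence relation generated by $R_\Sigma$, then $Z(C)$ is a class for $R'$, and $Z^t(Z(C))=C$. So $Z$ induces a bijection between the two sets of classes.

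In particular, $Z(U)=Y\setminus Z(X\setminus U)$ is open, and so is $Z^t(U')$. After shrinking, we may assume that $U'=Z(U)$. The image of $Z\cap(U\times U')$ in $B\times B'$ is then closed and is the graph of a bijection. We are in characteristic zero, so after further shrinking it is the graph of an isomorphism of smooth affine varieties. This gives (1) for $f_X$ and $g$. Lemma 2.5 gives (2) and (3).

It remains to show that $g=f_Y$. Let $\Psi$ be any equivalence with source $D^b(Y)$. Since $\Psi=(\Psi\Phi)\Phi^{-1}$, we have
$$R_\Psi\subset Z\circ R_{\Psi\Phi}\circ Z^t.$$
Adding $\Psi\Phi$ to $\Sigma$ shows that $R_\Psi$ preserves the general fibre of $g$. Applying this to the finitely many equivalences that define $f_Y$, we see that a general fibre of $f_Y$ lies in a fibre of $g$. Hence $d(Y)\le d(X)$. By symmetry $d(Y)=d(X)$, and so $g=f_Y$. ∎

**Proof of Theorem C.** Let $T_0^j$ be the sum of the summands of $V_0^j$ of level $j$. We first show that
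$$T_0^j\cong T_0'^j\qquad\text{for }j\le2\text{ and for }j\ge m-2.\tag{4.1}$$

We have $T_0^0=\mathbb Q$ and $T_0^1=0$. By (3.1), $T^2$ is the direct sum of $T_0^2$ and the level $2$ part of $\wedge^2H^1$. So the case $j=2$ follows from Lemma 3.4 by cancellation.

Now suppose that $m-2\le j\le m$. Level $j$ occurs in $V_0^k$ only when $j\le k\le2m-j$. Consider the level $j$ part of
$$\bigoplus_{k\equiv j\ (\mathrm{mod}\ 4)}V_0^k.$$
For $j=m$ and $j=m-1$, it is $T_0^j$. For $j=m-2$, it lies in degrees $m-2$ and $m+2$, and is isomorphic to $T_0^j\oplus T_0^j$ by hard Lefschetz. Lemma 3.5 now gives (4.1).

The summands of $\wedge^aH^1$ have level at most $\min(a,2q-a)$. By (3.1), $T^k$ is therefore isomorphic to the level $k$ part of
$$\bigoplus_{0\le a\le q}\wedge^aH^1\otimes T_0^{k-a}.$$
If $k\le2$ or $k\ge d-2$, only the indices covered by (4.1) occur. If $m\le5$, then (4.1) covers every index. In each case Lemma 3.4 and (4.1) give $T^k\cong T'^k$ as representations of $G$. By §3.1, $\mathbb T^k(f)\cong\mathbb T^k(g)$. ∎

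**Proof of Proposition 1.2.** By [De, §3.2], the image of $H^p(X;\mathbb Q)$ in $H^p(U;\mathbb Q)$ is the lowest weight subspace $W_p$, and holomorphic $p$-forms on $X$ inject into $H^p(U;\mathbb C)$. By semisimplicity of polarizable Hodge structures,
$$T^p(X)\cong\tau^pH^p(U;\mathbb Q).$$

We use two facts from Saito's theory [Sa]. First, the decomposition theorem for $f$ gives an isomorphism of mixed Hodge structures
$$H^p(U;\mathbb Q)\cong\bigoplus_kH^{p-k}(B,R^kf_*\mathbb Q).$$
Second, let $\mathbb L$ be a summand of some $R^kf_*\mathbb Q$. The mixed Hodge structure on $H^j(B,\mathbb L)$ is functorial in the variation $\mathbb L$. On a normal crossings compactification of $B$, its Hodge filtration is induced by the logarithmic de Rham complex of the Deligne extension $\overline{\mathcal L}$, filtered by
$$\mathsf F^r\big(\Omega^i(\log)\otimes\overline{\mathcal L}\big)=\Omega^i(\log)\otimes\mathsf F^{r-i}\overline{\mathcal L}.$$

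Write $R^kf_*\mathbb Q=\mathbb T^k(f)\oplus\mathbb L$. The variation $\mathbb L$ has no component of type $(0,k)$, so $\mathsf F^1\overline{\mathcal L}=\overline{\mathcal L}$. Then $\mathsf F^1$ is the whole logarithmic complex, and hence the whole of $H^j(B,\mathbb L)_{\mathbb C}$.

Thus $\mathrm{Gr}^W_pH^j(B,\mathbb L)$ has no component of type $(0,p)$, and by conjugation none of type $(p,0)$. So $\tau^pH^j(B,\mathbb L)=0$, and the formula follows. ∎
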